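\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{claim}{Claim}
\newtheorem{remark}{Remark}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\X{\mathcal{X}}
\def\O{\mathcal{O}}
\def\D{\mathsf{D}}
\def\p{\mathbf{p}}
\def\Ric{\operatorname{Ric}}
\def\tr{\operatorname{tr}}
\def\div{\operatorname{div}}
\def\supp{\operatorname{supp}}

\title{The Baire category method and non-uniqueness for the Einstein vacuum equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We combine an intermittent perturbation step with a Baire category argument to construct weak solutions of the Einstein vacuum equations in $3+1$ dimensions. The metrics are H\"older continuous with every exponent below one, and their Christoffel symbols are square integrable on every time slice. We show that such solutions are not determined by their past, even up to isometry.
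\end{abstract}

\maketitle

\section{Introduction}

For many evolution equations, convex integration shows that the weakest class in which the equation makes sense is too large to determine the evolution. For the Euler equations this was done by De Lellis and Sz\'ekelyhidi \cite{DS09,DS10}, using the Baire category method in the form developed by Kirchheim \cite{Kir}. Concentrated, or \emph{intermittent}, perturbations later gave similar results for the Navier--Stokes equations \cite{BV} and for the transport equation \cite{MS}. Sattig and Sz\'ekelyhidi \cite{SS} noticed that intermittent constructions need no quantitative iteration either. It is enough to have one perturbation step that closes a fixed fraction of an energy gap, and Baire's theorem then supplies the solutions.

In this paper we apply their idea to the Einstein vacuum equations
\begin{equation}\label{eq:EVE}
\Ric(g)=0 .
\end{equation}
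Smooth solutions are determined by their Cauchy data up to isometry \cite{CBG}. The local theory extends to data in $H^s$ with $s>2$ \cite{KR,ST}, and local existence is controlled by the $L^2$ norm of the curvature \cite{KRS}. The equations make sense with one derivative less, namely for continuous metrics with square integrable Christoffel symbols \cite{GT,LM}. This is the class in which Christodoulou formulates strong cosmic censorship \cite{Chr}. It is also the setting for distributional curvature bounds in Riemannian geometry \cite{LL,LLS}. The Cauchy problem has been solved at this regularity under symmetry assumptions \cite{LS}, and by Luk and Rodnianski \cite{LR} with additional regularity in the angular directions of a double null foliation. Without such structure it has, to our knowledge, remained open whether a weak solution is determined by its past.

The closest earlier constructions concern high-frequency gravitational waves. These act on the background like null dust, as found by Isaacson \cite{Isa} and Choquet-Bruhat \cite{CB}. Burnett \cite{Bur} conjectured that the high-frequency limits of smooth vacuum solutions are the solutions of the massless Einstein--Vlasov system; see \cite{GW,HL18,HL24,LR,Tou} for results in both directions. In those constructions the energy of each wave is transported along null geodesics, so there is no freedom once the data are fixed. We show that intermittency removes this restriction.

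\subsection{Weak solutions}
Let $\Sigma$ be a closed $3$-manifold, $M=[-1,1]\times\Sigma$ and $\Sigma_t=\{t\}\times\Sigma$. We fix a product Riemannian metric $m=dt^2+m_\Sigma$. The norm $|\cdot|$, the connection $\nabla$ and all unlabelled integrals refer to $m$. In particular $\nabla g$ includes the time derivative.

A \emph{spacetime metric} is a continuous Lorentzian metric $g$ on $M$, of signature $(-+++)$, for which $dt$ is timelike. If $g\in H^1(M)$, then the difference $\Gamma$ between its connection and $\nabla$ lies in $L^2$, and
\begin{equation}\label{eq:weakRic}
\Ric(g)_{\mu\nu}=\Ric(m)_{\mu\nu}+\nabla_\alpha\Gamma^\alpha_{\mu\nu}-\nabla_\mu\Gamma^\alpha_{\alpha\nu}
+\Gamma^\alpha_{\alpha\beta}\Gamma^\beta_{\mu\nu}-\Gamma^\alpha_{\mu\beta}\Gamma^\beta_{\alpha\nu}
\end{equation}
is a distribution in the interior of $M$. We call $g$ a \emph{weak solution} if this distribution vanishes.

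Fix any modulus of continuity $\omega$ with $\omega(r)/r\to\infty$ as $r\to0$, and let $C^\omega$ be the corresponding Banach space, normed in a finite atlas. For instance, if $\omega(r)=r\log(1/r)$ near $0$, then $C^\omega\subset C^{0,\alpha}$ for all $\alpha<1$. Our solutions lie in the class
\begin{equation}\label{eq:class}
g\in C^\omega(M),\qquad \nabla g\in C\big([-1,1];L^2(\Sigma)\big).
\end{equation}

A \emph{radiation metric} is a smooth spacetime metric whose scalar curvature $R_g$ vanishes and whose Ricci tensor is positive definite as a quadratic form. Smooth solutions of the Einstein--Euler system with positive pressure equal to one third of the density are of this type.

\begin{theorem}\label{thm:approx}
Every radiation metric is a limit in $C^\omega$ of weak solutions of \eqref{eq:EVE} in the class \eqref{eq:class}.
\end{theorem}

In fact weak solutions are generic in a suitable complete metric space, see Theorem~\ref{thm:main}.

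\subsection{The Cauchy problem}
Non-uniqueness for \eqref{eq:EVE} has to be understood modulo changes of coordinates. The natural ones at this regularity are the bi-Lipschitz maps of class $H^2$. We write $g\sim g'$ if there are non-empty open sets $V,V'\subset\{0<t<1\}$ and a bi-Lipschitz homeomorphism $\Psi:V'\to V$ of class $H^2$ with $\Psi^*g=g'$ almost everywhere. This relation is reflexive and symmetric. It covers all local isometries of class $C^1$, see Remark~\ref{rem:C1}.

\begin{theorem}\label{thm:nonunique}
Let $g_0$ be a radiation metric and $\delta>0$. There is an uncountable family of weak solutions of \eqref{eq:EVE} in the class \eqref{eq:class}, all within $\delta$ of $g_0$ in $C^\omega$, such that
\begin{enumerate}[(i)]
\item all of them coincide on $\{t\le0\}$;
\item no two of them are related by $\sim$.
\end{enumerate}
\end{theorem}

Thus the solutions have the same past and the same Cauchy data on $\Sigma_0$, but no two of them share any open piece of their future. The data are attained strongly and satisfy the vacuum constraint equations (Remark~\ref{rem:constraints}).

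\begin{remark}
Radiation metrics exist for every $\Sigma$. Let $\gamma$ be a metric on $\Sigma$ with constant scalar curvature, let $0<\varepsilon<1/2$, and put
\[
g_0=-dt^2+A(t)\gamma,\qquad A(t)=1+\varepsilon t-\tfrac16R_\gamma t^2 .
\]
Then $R_{g_0}=(3A''+R_\gamma)/A=0$. If $\gamma$ is flat, then $\Ric(g_0)=\frac{\varepsilon^2}{4A^2}(3dt^2+A\gamma)>0$. In general positivity holds once $\gamma$ is scaled so that its curvature is small. For $\Sigma=\T^3$ and $m$ flat, the energy profile in Section~\ref{sec:setup} can be taken of size $O(\varepsilon^2)$. So non-uniqueness occurs arbitrarily close to the flat spacetime in the norms of \eqref{eq:class}.
\end{remark}

We do not claim non-uniqueness for smooth initial data or for Lipschitz metrics. Our results also leave Burnett's conjecture and strong cosmic censorship untouched.

\subsection{Outline of the method}
The soft part of the argument follows \cite{SS}. We complete a set of smooth subsolutions in a metric that is weaker than the energy norm, and let $I$ be the largest gap between a prescribed energy profile and the actual energy. This functional is of Baire class 1 and its zeros are weak solutions. A perturbation property forces it to vanish at its points of continuity. Our subsolutions are radiation metrics, and the defect is the Ricci tensor.

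The perturbation step rests on three observations.
\begin{enumerate}
\item A gravitational wave with null phase $u$ subtracts a null dust $a^2\,du\otimes du$ from the Ricci tensor. If we prescribe $a$ freely, it also creates an indefinite error, which is linear in the amplitude of the wave.
\item We confine the wave to thin null tubes, where its gradient has size $\sigma^{-7/4}$ for a small parameter $\sigma$. We also concentrate a small part of the matter on sheets that cross along these tubes, with density $\sigma^{-2}$. This matter absorbs the error.
\item The concentrated matter acts as a strong lens, so geometric optics breaks down in the tubes. We design the lens so that the wave obeys the Schr\"odinger equation of a harmonic oscillator, and use its ground state.
\end{enumerate}
The sheets are a version of the Mikado flows of \cite{DaS}, and their metrics are modelled on Bonnor's beams of light \cite{Bon}. The ground state is a relative of Gaussian beams \cite{Ral}. The algebraic correctors are of the kind used in \cite{CB,Tou}.

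Section~\ref{sec:generic} contains the functional setup and reduces genericity to Proposition~\ref{prop:main}. Theorem~\ref{thm:nonunique} is proved in Section~\ref{sec:cauchy}, and Proposition~\ref{prop:main} in Section~\ref{sec:proof}.

\section{Genericity of weak solutions}\label{sec:generic}

We write $\langle\cdot,\cdot\rangle$ and $\tr$ for the inner product and trace of the Lorentzian metric $g$ under discussion. For covectors we set $\xi\odot\zeta=\xi\otimes\zeta+\zeta\otimes\xi$.

\subsection{Functional setup}\label{sec:setup}

\subsubsection{The space of subsolutions and its metric}
Fix a radiation metric $g_0$. Choose $\delta_0>0$ so that every symmetric tensor $g$ with $|g-g_0|\le\delta_0$ is Lorentzian with $dt$ timelike. By compactness there is $\Lambda>0$ such that
\begin{equation}\label{eq:Lambda}
2|\epsilon_1\odot\epsilon_2|^2\le\Lambda
\end{equation}
for all such $g$ and all $g$-unit covectors $\epsilon_1,\epsilon_2$ that are $g$-orthogonal to $dt$. The \emph{energy} and the \emph{defect} are
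\[
E(g)(t)=\int_{\Sigma_t}|\nabla g|^2,\qquad D(g)(t)=\int_{\Sigma_t}\tr_m\Ric(g).
\]
For a radiation metric $|\Ric(g)|\le\tr_m\Ric(g)$, so $D$ controls the $L^1$ norm of the Ricci tensor.

Fix a smooth function $e>E(g_0)+\Lambda D(g_0)$ on $[-1,1]$. A \emph{subsolution} is a radiation metric $g$ with
\begin{equation}\label{eq:sub}
|g-g_0|<\delta_0\ \text{ on }M,\qquad E(g)+\Lambda D(g)<e\ \text{ on }[-1,1].
\end{equation}
Let $\X_0$ be the set of subsolutions, and let $\X$ be its completion in the metric
\[
d(g,g')=\|g-g'\|_{C^\omega}+\sup_t\|\nabla(g-g')(t)\|_{L^1(\Sigma)} .
\]
Every $g\in\X$ is a spacetime metric with $\nabla g\in C([-1,1];L^1(\Sigma))$. By Fatou's lemma, $E(g)(t)\le e(t)$ for every $t$.

\subsubsection{Energy functional and statement of the main result}
For $g\in\X$ put
\[
i(g)(t)=e(t)-E(g)(t)\ge0,\qquad I(g)=\sup_t i(g)(t).
\]

\begin{theorem}\label{thm:main}
The set of $g\in\X$ which
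\begin{enumerate}
\item belong to the class \eqref{eq:class},
\item are weak solutions of \eqref{eq:EVE},
\item satisfy $E(g)(t)=e(t)$ for all $t\in[-1,1]$
\end{enumerate}
is residual in $\X$.
\end{theorem}

Since $g_0\in\X$ and residual sets are dense, this implies Theorem~\ref{thm:approx}. The proof consists of three claims.

\begin{claim}\label{clm:1}
$I$ is upper semicontinuous on $\X$, and hence of Baire class 1.
\end{claim}

\begin{claim}\label{clm:2}
$I$ vanishes at each of its points of continuity.
\end{claim}

\begin{claim}\label{clm:3}
If $I(g)=0$, then $g$ has properties (1)--(3). Moreover, every sequence $g_n\in\X_0$ converging to $g$ in $\X$ satisfies
\begin{equation}\label{eq:strong}
\|g_n-g\|_{H^1(M)}+\sup_t\|\Ric(g_n)(t)\|_{L^1(\Sigma)}\to0 .
\end{equation}
\end{claim}

A function of Baire class 1 on a complete metric space is continuous on a residual set, so the claims give Theorem~\ref{thm:main}.

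\subsubsection{Proof of the main result}

\begin{proof}[Proof of Claim~\ref{clm:1}]
If $g_n\to g$ in $\X$ and $t_n\to t$, then $\nabla g_n(t_n)\to\nabla g(t)$ in $L^1(\Sigma)$. By Fatou's lemma, $\limsup i(g_n)(t_n)\le i(g)(t)$. Since $[-1,1]$ is compact, it follows that $\limsup I(g_n)\le I(g)$.
\end{proof}

For Claim~\ref{clm:2} we use the following statement, proved in Section~\ref{sec:pert}. The cut-off $\chi$ is needed only in Section~\ref{sec:cauchy}.

\begin{proposition}[Quantitative perturbation property]\label{prop:pert}
Let $\kappa=29/30$. Given $g\in\X_0$, $\delta>0$ and a smooth $\chi:[-1,1]\to[0,1]$, there is $g_1\in\X_0$ such that
\begin{enumerate}[(i)]
\item $d(g_1,g)<\delta$;
\item $i(g_1)\le2\,i(g)$ everywhere, and $i(g_1)\le\kappa\,i(g)$ where $\chi=1$.
\end{enumerate}
If $\supp\chi$ lies in $\{t>\tau\}$, or in $\{t<\tau\}$, we can have $g_1=g$ outside that set.
\end{proposition}

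\begin{proof}[Proof of Claim~\ref{clm:2}]
Let $I$ be continuous at $g$ and take $g_n\in\X_0$ with $g_n\to g$. Proposition~\ref{prop:pert} with $\chi\equiv1$ gives $g_n'\in\X_0$ with $d(g_n',g_n)<1/n$ and $I(g_n')\le\kappa I(g_n)$. In the limit $I(g)\le\kappa I(g)$, so $I(g)=0$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:3}]
Property (3) is immediate. The map $t\mapsto\nabla g(t)$ is continuous in $L^1$ and bounded in $L^2$, so it is weakly continuous in $L^2$. Its $L^2$ norm is continuous by (3), and (1) follows.

Let $g_n\in\X_0$ converge to $g$. Then $I(g_n)\to0$ by Claim~\ref{clm:1}, and \eqref{eq:sub} gives $D(g_n)\le I(g_n)/\Lambda\to0$. For each $t$ we have $\nabla g_n(t)\rightharpoonup\nabla g(t)$ in $L^2(\Sigma)$ with convergence of the norms, so the convergence is strong. Dominated convergence in $t$ yields \eqref{eq:strong}. Since also $g_n^{-1}\to g^{-1}$ uniformly, we can pass to the limit in \eqref{eq:weakRic} and obtain (2).
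\end{proof}

\begin{remark}\label{rem:constraints}
The proof shows that the first and second fundamental forms of each slice converge in $C^0\cap H^1$ and in $L^2$ respectively, while $\Ric(g_n)(t)\to0$ in $L^1(\Sigma)$. By the Gauss--Codazzi equations, the vacuum constraints hold in the sense of distributions on every slice.
\end{remark}

\subsection{The main proposition}
Let $g$ be a smooth spacetime metric, extended smoothly a little beyond $M$. A \emph{null chart} is a coordinate box $(v,u,y^1,y^2)$ on which
\begin{equation}\label{eq:chart}
\operatorname{grad}_gu=\partial_v,\qquad \tfrac12\le(g_{ab})_{a,b=1,2}\le2 .
\end{equation}
Here and below $a,b$ used as indices refer to the coordinates $y^1,y^2$.

For every point $x_0$ and every null covector $\xi\neq0$ at $x_0$ there is a null chart with $du(x_0)=\xi$. To see this, solve $\langle du,du\rangle=0$ near $x_0$ by characteristics. Complete $u$ to coordinates $(u,y)$ on the slice through $x_0$, and extend them along the flow of $\operatorname{grad}_gu$, with flow parameter $v$. A linear change of $y$ gives $g_{ab}(x_0)=\delta_{ab}$.

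The next proposition says that any null dust contained in the Ricci tensor can be exchanged for energy. No transport equation is imposed on the dust.

\begin{proposition}\label{prop:main}
Let $g$ be a radiation metric with $|g-g_0|<\delta_0$. Let $a_1,\dots,a_J\in C^\infty(M)$ have pairwise disjoint supports, each contained in a null chart with null coordinate $u_j$. Assume that
\[
S:=\Ric(g)-\sum_ja_j^2\,du_j\otimes du_j>0,
\]
and put $G(t)=\sum_j\int_{\Sigma_t}a_j^2|du_j|^2$. Then for every smooth $q:[-1,1]\to(\Lambda,\infty)$ and every $\delta>0$ there is a radiation metric $g_1$ such that, for all $t$,
\begin{subequations}\label{eq:mainest}
\begin{align}
d(g_1,g)&<\delta,\\
|E(g_1)-E(g)-qG|&<\delta,\\
|D(g_1)-D(g)+G|&<\delta .
\end{align}
\end{subequations}
If all supports lie in $\{t>\tau\}$, or all lie in $\{t<\tau\}$, we can have $g_1=g$ outside that set.
\end{proposition}

\subsection{Proof of the quantitative perturbation property}\label{sec:pert}

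\begin{lemma}\label{lem:algebra}
Let $T$ be a positive definite symmetric tensor at a point, with $\tr T=0$. There is a null covector $\xi$ with $T-\xi\otimes\xi>0$ and $|\xi|^2\ge\frac18\tr_mT$.
\end{lemma}

\begin{proof}
Write $T=\sum_{j=1}^4\zeta_j\otimes\zeta_j$. The matrix $(\langle\zeta_j,\zeta_l\rangle)$ is symmetric and trace-free. It is therefore orthogonally similar to a matrix with zero diagonal: choose a unit vector on which its quadratic form vanishes and continue in the orthogonal complement. Orthogonal recombination of the $\zeta_j$ preserves $T$, so we may assume that all $\zeta_j$ are null. Take the longest one and divide it by $\sqrt2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pert}]
Put $f=\tr_m\Ric(g)>0$. By Lemma~\ref{lem:algebra} and compactness, every subset of $M$ of sufficiently small diameter lies in a null chart on which
\[
\Ric(g)-du\otimes du>0,\qquad |du|^2>f/9 .
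\]
Choose finitely many smooth functions $\chi_l(t)\ge0$ with short supports and $\sum_l\chi_l^2=1$, such that $\chi_l$ and $\chi_{l'}$ have disjoint supports if $|l-l'|\ge2$. Divide $\Sigma$, up to a null set, into finitely many small disjoint open sets $W_p$ with $\sup_{W_p}f(t,\cdot)\le\frac54\inf_{W_p}f(t,\cdot)$ for all $t$. Pick $b_{p,0},b_{p,1}\in C_c^\infty(W_p;[0,1])$ with disjoint supports, each with $\int b_{p,j}^2\ge\frac5{12}|W_p|$.

The functions $\chi\,\chi_l\,b_{p,\,l\bmod2}$ have pairwise disjoint supports and satisfy the hypothesis of Proposition~\ref{prop:main}. The corresponding $G$ obeys
\[
\tfrac1{27}\chi^2D(g)\le G<D(g).
\]
Apply Proposition~\ref{prop:main} with $q=i(g)/D(g)$, which is smooth and exceeds $\Lambda$ by \eqref{eq:sub}. With $\theta=1-G/D(g)\in(0,1]$ we get
\[
|i(g_1)-\theta\,i(g)|<\delta,\qquad |D(g_1)-\theta D(g)|<\delta .
\]
The continuous function $\theta\,(i(g)-\Lambda D(g))$ is positive on $[-1,1]$, and $\theta\le26/27<\kappa$ where $\chi=1$. After decreasing $\delta$ we therefore have $g_1\in\X_0$ and (ii).
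\end{proof}

\section{Non-uniqueness}\label{sec:cauchy}

We now run the category argument in a closed subset of $\X$ whose elements have a common past.

\subsection{Functional setup}
As in the construction of wild initial data in \cite{DS10}, we first close the energy gap for $t\le0$ while keeping a smooth subsolution for $t>0$.

\begin{lemma}\label{lem:past}
Let $\delta>0$ and $\tau_n=2^{-n-1}$. There are $g_n\in\X_0$ converging to some $g^*\in\X$ such that $d(g^*,g_0)<\delta$, $g_n=g^*$ on $\{t\ge\tau_n\}$, and
\[
i(g^*)(t)=0\ \text{ for }t\le0,\qquad i(g^*)(t)\to0\ \text{ as }t\downarrow0 .
\]
\end{lemma}

\begin{proof}
Starting from $g_0$, obtain $g_{n+1}$ from $g_n$ by Proposition~\ref{prop:pert}, with $\chi=1$ on $[-1,\tau_{n+1}]$ and $\supp\chi\subset[-1,\tau_n)$. We require
\[
d(g_{n+1},g_n)<2^{-n-1}\delta,\qquad 2\|\nabla g_n\|_{L^\infty}\,d(g_{n+1},g_n)\le\kappa^n .
\]
The sequence converges to some $g^*$ with $d(g^*,g_0)<\delta$, and $g_n=g^*$ for $t\ge\tau_n$. By induction $i(g_n)\le\kappa^nI(g_0)$ for $t\le\tau_n$. On $[\tau_{n+1},\tau_n]$ this gives $i(g^*)=i(g_{n+1})\le2\kappa^nI(g_0)$. For $t\le0$,
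\begin{align*}
\|\nabla(g_{n+1}-g_n)(t)\|_{L^2}^2
&=E(g_{n+1})(t)-E(g_n)(t)-2\int_{\Sigma_t}\nabla g_n\cdot\nabla(g_{n+1}-g_n)\\
&\le i(g_n)(t)+\kappa^n\le(I(g_0)+1)\kappa^n .
\end{align*}
Hence $\nabla g_n(t)$ converges strongly in $L^2$, and $i(g^*)(t)=0$.
\end{proof}

Let $\X_0'$ be the set of metrics $g$ that equal $g^*$ on $\{t\le\tau\}$ for some $\tau>0$, and that are smooth and satisfy all conditions of a subsolution on $\{t>0\}$. It contains $g^*$.

For such $g$ and $\tau_n<\tau$, let $g^{(n)}$ be equal to $g_n$ on $\{t\le\tau\}$ and to $g$ on $\{t\ge\tau_n\}$. Then $g^{(n)}\in\X_0$ and $g^{(n)}\to g$. Thus $\X_0'\subset\X$, and we let $\X'$ be its closure. All elements of $\X'$ coincide on $\{t\le0\}$.

\begin{claim}\label{clm:4}
The set $\{I=0\}$ is residual in $\X'$.
\end{claim}

\begin{claim}\label{clm:5}
If $g\in\X$ and $I(g)=0$, then $\{g'\in\X':g'\sim g\}$ is meager in $\X'$.
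\end{claim}

\begin{proof}[Proof of Theorem~\ref{thm:nonunique}]
By Claim~\ref{clm:4} and Baire's theorem, the set
\[
\mathcal R=\{g\in\X':I(g)=0,\ d(g,g_0)<\delta\}
\]
is not meager in $\X'$. By Claim~\ref{clm:3} it consists of weak solutions in the class \eqref{eq:class}. Take a maximal subset of $\mathcal R$ in which no two distinct elements are related by $\sim$. Every element of $\mathcal R$ is related to a member of this subset. If the subset were countable, $\mathcal R$ would be meager by Claim~\ref{clm:5}.
\end{proof}

\subsection{Proof of the claims}

\begin{proof}[Proof of Claim~\ref{clm:4}]
Let $g\in\X_0'$, so that $I(g)>0$. Choose $\tau\in(0,\frac12)$ such that $g=g^*$ and $i(g)\le I(g)/4$ for $t\le2\tau$. Take $n$ with $\tau_n<\tau$, and apply Proposition~\ref{prop:pert} to $g^{(n)}$ with $\supp\chi\subset(\tau,1]$ and $\chi=1$ on $[2\tau,1]$. The resulting increment vanishes for $t\le\tau$, and $g^{(n)}=g$ for $t\ge\tau_n$. Adding this increment to $g$ gives $g_1\in\X_0'$, as close to $g$ as we like, with $I(g_1)\le\kappa I(g)$. The proofs of Claims~\ref{clm:1} and~\ref{clm:2} now apply to the restriction of $I$ to $\X'$.
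\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:5}]
For a spacetime metric $g\in H^1$ and a vector field $Z\in H^1\cap L^\infty$ with compact support in the interior of $M$, set
\[
\mathcal Q_g(Z)=\int\big(\nabla^g_\alpha Z^\alpha\,\nabla^g_\beta Z^\beta-\nabla^g_\alpha Z^\beta\,\nabla^g_\beta Z^\alpha\big)\,d\mathrm{vol}_g .
\]
For smooth $g$, integration by parts gives $\mathcal Q_g(Z)=\int\Ric(g)(Z,Z)\,d\mathrm{vol}_g$. By \eqref{eq:strong}, it follows that $\mathcal Q_g\equiv0$ whenever $I(g)=0$.

Suppose that $\Psi$ is bi-Lipschitz and of class $H^2$, and that $\Psi^*g=g'$. Push-forward by $\Psi$ preserves $H^1\cap L^\infty$. By the chain and product rules for Sobolev functions, the Christoffel symbols transform in the usual way almost everywhere. Hence $\mathcal Q_{g'}(Z)=\mathcal Q_g(\Psi_*Z)$.

Now fix $g$ with $I(g)=0$. Let $B,B^*$ be coordinate balls with closures in $\{0<t<1\}$, taken from a countable base, and let $N\in\mathbb N$. Let $\mathcal I$ be the set of $g'\in\X'$ for which there is an $N$-bi-Lipschitz embedding $\Psi:B\to\overline{B^*}$ with $\|\Psi\|_{H^2}\le N$ and $\Psi^*g=g'$ on $B$. Countably many such sets cover $\{g'\sim g\}$.

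The set $\mathcal I$ is closed. Indeed, a sequence of such maps has a subsequence converging uniformly and strongly in $H^1$, and $g$ is continuous. The set $\mathcal I$ does not meet $\X_0'$, because $\mathcal Q_{g'}(Z)>0$ for $g'\in\X_0'$ and $0\ne Z\in C_c^\infty(B)$. As $\X_0'$ is dense, $\mathcal I$ is nowhere dense.
\end{proof}

\begin{remark}\label{rem:C1}
A $C^1$ diffeomorphism $\Psi$ with $\Psi^*g=g'$, where $g,g'\in C^0\cap H^1$, is locally of class $H^2$. To see this, work in coordinates near a point $x_0$ and let $\delta_zf=f(\cdot+z)-f$. Put $\Xi=D\Psi(x_0)^Tg(\Psi(x_0))\,\delta_z\Psi$. Applying $\delta_z$ to $g'=D\Psi^T(g\circ\Psi)D\Psi$ gives
\[
|D\Xi+D\Xi^T|\le\varepsilon|D\Xi|+C|\delta_zg'|+C|\delta_z(g\circ\Psi)|,
\]
where $\varepsilon$ is as small as we like near $x_0$ for small $z$. Korn's inequality with a cut-off then yields $\|\delta_zD\Psi\|_{L^2}\le C|z|$ near $x_0$.
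\end{remark}

\section{Proof of the main proposition}\label{sec:proof}

Three parameters are chosen in turn: a density $\rho_0$, a concentration parameter $\sigma$, and finally a length $\ell\to0$. Constants $C$ are independent of $\sigma$ and $\ell$. The constants in $O(\cdot)$ and $\O(\cdot)$ may depend on everything except $\ell$.

\subsection{Frames and profiles}
Choose pairwise disjoint neighborhoods of the supports of the $a_j$ inside their null charts, and let $V$ be their union. If the supports lie on one side of $\{t=\tau\}$, we choose $V$ on that side. We treat all pieces at once and drop the index $j$. Fix $\rho_1\in C^\infty(M;[0,1])$ that equals $1$ near $\supp a$ and has compact support $K\subset V$.

Put $\xi=du$ and $k=\partial_v$. By \eqref{eq:chart},
\[
g^{\alpha\beta}\xi_\beta=k^\alpha,\qquad g^{uu}=g^{ua}=0,\qquad (g^{ab})=(g_{ab})^{-1}.
\]
Choose smooth $g$-orthonormal covectors $\epsilon_1,\epsilon_2$ that are orthogonal to $\xi$ and $dt$, and a null covector $\eta$ with $\eta(k)=1$. Put $\pi=\epsilon_1\otimes\epsilon_1+\epsilon_2\otimes\epsilon_2$.

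The polarization of the wave is $\p=(\epsilon_1+c\,\xi)\odot\epsilon_2$, where $c>0$ is a function of $x$. By \eqref{eq:Lambda} and $q>\Lambda$, there is a unique smooth choice of $c$ for which the last of the following identities holds:
\begin{equation}\label{eq:pol}
\p(k,\cdot)=0,\qquad\tr\p=0,\qquad\langle\p,\p\rangle=2,\qquad 2|\p|^2=q(t).
\end{equation}

In coordinates, with $\Gamma_{\gamma\mu\nu}=\frac12(\partial_\mu g_{\gamma\nu}+\partial_\nu g_{\gamma\mu}-\partial_\gamma g_{\mu\nu})$,
\begin{equation}\label{eq:Ric}
\begin{split}
\Ric_{\mu\nu}={}&\tfrac12g^{\alpha\beta}\big(\partial_\alpha\partial_\mu g_{\beta\nu}+\partial_\alpha\partial_\nu g_{\beta\mu}-\partial_\alpha\partial_\beta g_{\mu\nu}-\partial_\mu\partial_\nu g_{\alpha\beta}\big)\\
&+g^{\alpha\beta}g^{\gamma\delta}\big(\Gamma_{\gamma\mu\alpha}\Gamma_{\delta\nu\beta}-\Gamma_{\gamma\mu\nu}\Gamma_{\delta\alpha\beta}\big).
\end{split}
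\end{equation}
The symbol of the first line, acting on a symmetric tensor $b$, is
\[
L(\zeta)b=\tfrac12\big(\zeta\odot b(\zeta^\sharp,\cdot)-\langle\zeta,\zeta\rangle b-(\tr b)\,\zeta\otimes\zeta\big),
\]
and $\tr L(\zeta)b=b(\zeta^\sharp,\zeta^\sharp)-\langle\zeta,\zeta\rangle\tr b$. For a covector $\zeta$ define
\[
\mathcal J\zeta=\eta\odot\zeta-\zeta(k)\,\eta\otimes\eta-\langle\eta,\zeta\rangle\pi .
\]
Then
\begin{equation}\label{eq:J}
(\mathcal J\zeta)(k,\cdot)=\zeta,\qquad\tr\mathcal J\zeta=0,\qquad L(\xi)\mathcal J\zeta=\tfrac12\,\xi\odot\zeta .
\end{equation}

We use fast variables $(U,Y)\in\T^1\times\T^2=\R^3/\mathbb Z^3$ and $\varphi\in\R/(2\pi/\lambda)\mathbb Z$, where $\lambda$ is fixed in \eqref{eq:lambda}. A \emph{profile} is a tensor field depending smoothly on $(x,\ell,U,Y,\varphi)$, for $x\in M$ and small $\ell\ge0$, that is independent of the fast variables for $x\notin K$. It defines a field on $M$ through the substitution
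\begin{equation}\label{eq:subst}
U=u/\ell,\qquad Y=y/\ell,\qquad\varphi=u/\ell^2 .
\end{equation}
We write $\O(\ell^j)$ for $\ell^j$ times a profile, and a prime for $\partial_\varphi$. Under \eqref{eq:subst} the derivative $\partial_\alpha$ acts as
\[
\partial_\alpha+\ell^{-1}\D_\alpha+\ell^{-2}\xi_\alpha\partial_\varphi,\qquad \D=du\,\partial_U+dy^a\,\partial_{Y^a}.
\]
Note that
\[
\langle\xi,\D\rangle=0,\qquad\Delta:=\langle\D,\D\rangle=g^{ab}(x)\,\partial_{Y^a}\partial_{Y^b}.
\]
By Fourier series we can invert $\partial_\varphi$, $\partial_U$ and $\Delta$ on profiles with zero mean in $\varphi$, $U$ and $Y$ respectively. We always take the solution with zero mean.

\begin{lemma}\label{lem:average}
Let $f(x,U,Y,\varphi)$ be continuous and independent of the fast variables for $x\notin K$, and let $\bar f(x)$ be its mean over them. Under \eqref{eq:subst}, $\int_{\Sigma_t}f\to\int_{\Sigma_t}\bar f$ as $\ell\to0$, uniformly in $t$.
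\end{lemma}

\begin{proof}
By uniform approximation it suffices to consider one non-constant Fourier mode with a smooth coefficient supported in one chart. The null vector $k$ is transverse to the slices, so $(t,u,y)$ are coordinates there. The integral is a Fourier transform in $(u,y)$, evaluated at a frequency whose length tends to infinity.
\end{proof}

\subsection{The building blocks}

\subsubsection{The sheets of matter}
For $n\in\{0,\pm e_1,\pm e_2\}\subset\mathbb Z^2$ let
\[
k_n=\partial_u+n^a\partial_{y^a}+c_n(x)\,\partial_v,\qquad \xi_n=g(k_n,\cdot),
\]
where $c_n$ is the unique function that makes $k_n$ null. Then $\xi_n(k)=1$. Moreover $k_n+k_{-n}-2k_0=-g_{ab}n^an^b\,\partial_v$, so the five vectors $k_n$ span the tangent space. Hence $\sum_n\xi_n\otimes\xi_n$ is positive definite.

Fix an even smooth function $0\le\chi_0\le1$ that equals $1$ on $[-\frac18,\frac18]$ and is supported in $[-\frac14,\frac14]$. Fix a smooth non-decreasing $\chi_1$ with $\chi_1(z)=z^2$ on $[0,1]$ that is constant on $[2,\infty)$. For $Y\in[-\frac12,\frac12]^2$ put $r(x,Y)=(g_{ab}(x)Y^aY^b)^{1/2}$, and for $\sigma<1/16$ set
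\[
\Phi(x,Y)=\int_{r(x,Y)}^\infty\chi_1(z/\sigma)\chi_0(z)\,\frac{dz}z,\qquad \Phi_n=\Phi(x,Y-nU).
\]
These are smooth functions on the torus. Since $-\Delta\Phi=r^{-1}\partial_r(\chi_1(r/\sigma)\chi_0(r))$, we have $-\Delta\Phi\ge-C$ everywhere. For $r\le\sigma$,
\[
\Phi=\Phi_\sigma^0-\frac{r^2}{2\sigma^2},\qquad-\Delta\Phi=\frac2{\sigma^2},
\]
where $\Phi^0_\sigma$ is a constant.

Put $\rho=\rho_0\rho_1$ with a constant $\rho_0>0$, and define
\[
h_1=\rho\sum_n\Phi_n\,\xi_n\otimes\xi_n .
\]
As $\xi_n$ is null and $\D(k_n)\Phi_n=(\partial_U+n\cdot\partial_Y)\Phi_n=0$,
\begin{equation}\label{eq:B}
\mathcal B:=L(\D)h_1=-\frac\rho2\sum_n\Delta\Phi_n\;\xi_n\otimes\xi_n .
\end{equation}
This tensor is trace-free and has zero mean. Choose $c_0>0$ with $S\ge2c_0m$ on $M$. We now fix $\rho_0$ so small, independently of $\sigma$, that
\begin{equation}\label{eq:Blower}
\mathcal B\ge-c_0m .
\end{equation}
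On the \emph{core}
\[
\mathcal K=\{x\in\supp a,\ |U|\le\sigma/4,\ r\le\sigma/4\}
\]
we have $r(x,Y-nU)\le\sigma$ for all five $n$. Hence, on $\mathcal K$,
\begin{equation}\label{eq:core}
\mathcal B\ge C^{-1}\sigma^{-2}m,\qquad h_1(k,k)=-\frac{5\rho_0}{2\sigma^2}\,r^2+W(x,U),
\end{equation}
where $W=\rho_0\big(5\Phi^0_\sigma-\sigma^{-2}(g_{11}+g_{22})U^2\big)$.

\subsubsection{The wave}
Set
\begin{equation}\label{eq:lambda}
s=\sigma^{5/4},\qquad\lambda=\Big(\frac2{5\rho_0}\Big)^{1/2}\frac\sigma{s^2}.
\end{equation}
For $|U|<\frac12$ let $\vartheta(x,U)$ be a smooth solution of $\partial_v\vartheta=\frac1{\lambda s^2}-\frac\lambda2W$ in the chart. Define
\[
\psi=c_\sigma\,a\,(\det g_{ab})^{1/4}\,\chi_0(U/\sigma)\,\chi_0(r/\sigma)\,\exp\Big(-\frac{r^2}{2s^2}-\mathrm i\vartheta\Big),
\]
extended periodically. The constant $c_\sigma>0$ is chosen so that
\begin{equation}\label{eq:norm}
\int_{\T^3}|\psi|^2\,dU\,dY=4a^2 .
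\end{equation}
Then $c_\sigma\le C(\sigma s^2)^{-1/2}=C\sigma^{-7/4}$, and $\psi$ is supported in $\mathcal K$.

\begin{lemma}\label{lem:wave}
Let $\mathcal S\psi=-\mathrm i\partial_v\psi-\frac1{2\lambda}\Delta\psi-\frac\lambda2h_1(k,k)\psi$. Then
\[
|\psi|+|\mathcal S\psi|\le C\sigma^{-7/4},\qquad\int_{\T^3}|\psi|\,dU\,dY\le C\sigma^{7/4}.
\]
\end{lemma}

\begin{proof}
The bounds for $\psi$ follow from the bound for $c_\sigma$. The Gaussian $\mathcal G=\exp(-r^2/2s^2)$ satisfies $\Delta\mathcal G=(r^2s^{-4}-2s^{-2})\mathcal G$. By \eqref{eq:core} and \eqref{eq:lambda}, on $\mathcal K$,
\[
-\frac1{2\lambda}\Delta\mathcal G-\frac\lambda2h_1(k,k)\,\mathcal G=\Big(\frac1{\lambda s^2}-\frac\lambda2W\Big)\mathcal G=(\partial_v\vartheta)\,\mathcal G .
\]
This cancels the term in which $-\mathrm i\partial_v$ falls on the phase. Two kinds of terms remain. Those in which $\partial_v$ falls on the other factors are bounded by $Cc_\sigma$, because $|\partial_vr|\le Cr$. Those in which $\Delta$ differentiates $\chi_0(r/\sigma)$ are supported where $r\ge\sigma/8$. They are bounded by $Cc_\sigma\sigma^{-1}\exp(-\sigma^{-1/2}/128)\le Cc_\sigma$.
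\end{proof}

The wave is
\[
w=\phi\,\p,\qquad\phi=\lambda^{-1}\operatorname{Re}\big(\psi\,\mathrm e^{\mathrm i\lambda\varphi}\big).
\]
The mean of $\langle w',w'\rangle$ over $\varphi$ equals $|\psi|^2$.

\subsubsection{The beam of dust}
The dust to be removed has to be concentrated in the same way as the wave. By \eqref{eq:norm}, the function $f=\frac14|\psi|^2-a^2$ has zero mean. Let $f_1(x,U)$ be its mean over $Y$, and solve
\[
-\partial_U^2F=f_1,\qquad-\tfrac12\Delta H=f-f_1 .
\]
Put $h_2=F\pi+H\,\xi\otimes\xi$ and $h=h_1+h_2$. Since $\D F=\xi\,\partial_UF$, $\pi(k,\cdot)=0$ and $\tr\pi=2$, we get $L(\D)h_2=f\,\xi\otimes\xi$. Therefore
\begin{equation}\label{eq:h}
L(\D)h=\mathcal B+\big(\tfrac14|\psi|^2-a^2\big)\xi\otimes\xi,\qquad h(k,k)=h_1(k,k).
\end{equation}

\subsection{The new Ricci tensor}

\begin{lemma}\label{lem:Ricci}
For sufficiently small $\sigma$ there are profiles $w_1,w_2$, vanishing for $x\notin K$, such that
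\[
\tilde g=g+\ell^2(h+w)+\ell^3w_1+\ell^4w_2
\]
satisfies $\Ric(\tilde g)=T+\O(\ell)$. Here $T$ is a profile independent of $\ell$ with
\begin{equation}\label{eq:T}
\tr T=0,\qquad T\ge c_0m,\qquad \bar T=S .
\end{equation}
\end{lemma}

\begin{proof}
For any choice of $w_1,w_2$ we have
\begin{equation}\label{eq:expand}
\begin{gathered}
\tilde g^{\alpha\beta}=g^{\alpha\beta}-\ell^2(h+w)^{\alpha\beta}+\O(\ell^3),\qquad
\partial_\alpha\tilde g=\partial_\alpha g+\xi_\alpha w'+\O(\ell),\\
\partial_\alpha\partial_\beta\tilde g=\ell^{-2}\xi_\alpha\xi_\beta w''+\O(\ell^{-1}).
\end{gathered}
\end{equation}
Write $\div b=g^{\alpha\beta}\D_\alpha b_{\beta\,\cdot}$. The part of $L(\xi+\D)$ that is linear in both $\xi$ and $\D$ is
\[
L_1b=\tfrac12\big(\D\odot b(k,\cdot)+\xi\odot(\div b-\D\tr b)\big).
\]
We insert $\tilde g$ into \eqref{eq:Ric} and collect powers of $\ell$.

\emph{Order $\ell^{-2}$.} The coefficient is $L(\xi)w''$, which vanishes by \eqref{eq:pol}.

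\emph{Order $\ell^{-1}$.} The coefficient is $L(\xi)w_1''+L_1w'=L(\xi)w_1''+\frac12\xi\odot\div w'$. By \eqref{eq:J} it vanishes if we define $w_1$ by
\[
w_1'=-\mathcal J\div w .
\]

\emph{Order $1$.} We write $\equiv$ for equality up to a term $\xi\odot\zeta$, where $\zeta$ is a profile with zero mean in $\varphi$. Besides $\Ric(g)$, $L(\D)h$ and $L(\xi)w_2''$, there are four contributions.

\begin{enumerate}[(a)]
\item The terms containing $\D$. Since $w_1'(k,\cdot)=-\div w$ and $\tr w=\tr w_1=0$,
\[
L(\D)w+L_1w_1'=-\tfrac12\Delta w+\tfrac12\,\xi\odot\div w_1'\equiv-\tfrac12\Delta w .
\]

\item The terms in the first line of \eqref{eq:Ric} with one derivative $\xi\partial_\varphi$ and one slow derivative. Those with a factor $\xi_\mu$ or $\xi_\nu$ are $\equiv0$. Also $k^\beta\partial_\mu w'_{\beta\nu}=\partial_\mu w'_{v\nu}=0$. What remains is
\[
-\partial_vw'=-(\partial_v\phi')\,\p-\phi'\,\partial_v\p .
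\]

\item The change of the inverse metric in the first line of \eqref{eq:Ric}:
\[
-\tfrac12(h+w)^{\alpha\beta}\big(\xi_\alpha\xi_\mu w''_{\beta\nu}+\xi_\alpha\xi_\nu w''_{\beta\mu}-\xi_\alpha\xi_\beta w''_{\mu\nu}-\xi_\mu\xi_\nu w''_{\alpha\beta}\big).
\]
This is
\[
\equiv\tfrac12h(k,k)\,w''+\tfrac12\langle w,w''\rangle\,\xi\otimes\xi
\equiv\tfrac12h(k,k)\,w''-\tfrac12|\psi|^2\,\xi\otimes\xi .
\]

\item The second line of \eqref{eq:Ric}. At this order $\Gamma_{\gamma\mu\nu}$ changes by $\frac12(\xi_\mu w'_{\gamma\nu}+\xi_\nu w'_{\gamma\mu}-\xi_\gamma w'_{\mu\nu})$. The terms linear in this change have the form $\phi'B(x)$, where $B$ depends only on $g$, the chart and $\p$. By \eqref{eq:pol} the quadratic terms equal
\[
\tfrac14\langle w',w'\rangle\,\xi\otimes\xi\equiv\tfrac14|\psi|^2\,\xi\otimes\xi .
\]
\end{enumerate}

Since $\tr(\xi\odot\eta)=2$, we can subtract a multiple of $\xi\odot\eta$ from $B-\partial_v\p$ to obtain a trace-free tensor $B_0(x)$, independent of $\sigma$. By \eqref{eq:h}, the multiples of $|\psi|^2\xi\otimes\xi$ cancel. The coefficient of order $1$ is therefore
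\[
S+\mathcal B+\mathcal F+\xi\odot\zeta+L(\xi)w_2'',
\]
where $\zeta$ has zero mean in $\varphi$ and
\begin{align*}
\mathcal F&=\big(-\partial_v\phi'-\tfrac12\Delta\phi+\tfrac12h_1(k,k)\phi''\big)\p+\phi'B_0\\
&=\operatorname{Re}\big(\mathrm e^{\mathrm i\lambda\varphi}\mathcal S\psi\big)\p+\operatorname{Re}\big(\mathrm i\,\mathrm e^{\mathrm i\lambda\varphi}\psi\big)B_0 .
\end{align*}
Define $w_2$ by $w_2''=-2\mathcal J\zeta$. By \eqref{eq:J} this leaves $T=S+\mathcal B+\mathcal F$.

The three summands are trace-free, and the last two have zero mean. Outside $\mathcal K$ we have $\mathcal F=0$, so $T\ge c_0m$ by \eqref{eq:Blower}. On $\mathcal K$, \eqref{eq:core} and Lemma~\ref{lem:wave} give
\[
\mathcal B+\mathcal F\ge\big(C^{-1}\sigma^{-2}-C\sigma^{-7/4}\big)m\ge0
\]
for small $\sigma$.
\end{proof}

\subsection{Restoring the scalar curvature}
The metric $\tilde g$ has scalar curvature $\O(\ell)$, and we need it to vanish exactly. Recall that $\Omega^2\tilde g$ has scalar curvature $\Omega^{-3}P(\tilde g,\Omega)$, where
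\[
P(\tilde g,\Omega)=R_{\tilde g}\,\Omega-6\,\Box_{\tilde g}\Omega .
\]
Solving this wave equation at once would lose powers of $\ell$, so we first improve the error. All wave equations below are solved with zero Cauchy data on $\Sigma_{t_*}$. We take $t_*=1$ if $K\subset\{t<\tau\}$ is required, and $t_*=-1$ otherwise.

\begin{lemma}\label{lem:formal}
For every $N\ge1$ we can add to $\tilde g$ a term $\O(\ell^3)$, vanishing for $x\notin K$, and find $\Omega_N=1+\sum_{j=1}^{N-1}\ell^jz_j(x)$ with smooth $z_j$, so that
\[
\Ric(\tilde g)=T+\O(\ell),\qquad P(\tilde g,\Omega_N)=\O(\ell^N).
\]
\end{lemma}

\begin{proof}
The case $N=1$ follows from \eqref{eq:T}. Additions of size $\O(\ell^3)$ preserve \eqref{eq:expand}. Suppose that $P=\ell^jf+\O(\ell^{j+1})$ with $j\ge1$ and $f$ independent of $\ell$. We remove $f$ in three steps.

\emph{The mean.} Add $\ell^jz_j(x)$ to $\Omega$. By \eqref{eq:expand} and $R_{\tilde g}=\O(\ell)$, this changes $f$ by $-6\Box_gz_j$ plus a term linear in $w'$. The latter has zero mean in $\varphi$. Solving $6\Box_gz_j=\bar f$, we reduce to the case $\bar f=0$. Then $f=0$ for $x\notin K$.

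\emph{The dependence on $(U,Y)$.} Add $\ell^{j+2}b(x,U,Y)$ to $\tilde g$. The first derivatives of $\tilde g$ change by $\O(\ell^{j+1})$. By \eqref{eq:Ric} and \eqref{eq:expand}, the Ricci tensor changes by
\[
\ell^j\big(L(\D)b+\text{terms linear in }w''\big)+\O(\ell^{j+1}),
\]
where the coefficients of $w''$ do not depend on $\varphi$. The term $\Box_{\tilde g}\Omega$ changes by $\O(\ell^{j+1})$. So the mean of $f$ over $\varphi$ changes by $\tr L(\D)b$. For $b=b_1(x,U,Y)\,g+b_2(x,U)\,\eta\otimes\eta$ this equals $-3\Delta b_1+\partial_U^2b_2$. Any function of $(x,U,Y)$ with zero mean over $(U,Y)$ has this form. We can thus reduce to the case where $f$ has zero mean in $\varphi$.

\emph{The dependence on $\varphi$.} Add $\ell^{j+4}b_3(x,U,Y,\varphi)\,\eta\otimes\eta$ to $\tilde g$. The Ricci tensor changes by $\ell^jL(\xi)(b_3''\,\eta\otimes\eta)+\O(\ell^{j+1})$, and $f$ changes by $b_3''$. Choose $b_3''=-f$.

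Now $P=\O(\ell^{j+1})$, and the Ricci tensor has changed only by $\O(\ell^j)$.
\end{proof}

Take $N=7$ and let $z$ solve the linear wave equation $P(\tilde g,z)=-P(\tilde g,\Omega_7)$. After division by $-6$ it reads
\[
\tilde g^{\alpha\beta}\nabla_\alpha\nabla_\beta z+A^\alpha\nabla_\alpha z+A_0z=\O(\ell^7).
\]
The fields $\tilde g^{-1}$, $\nabla\tilde g^{-1}$, $A^\alpha$ and $A_0$ are $\O(1)$, and each further derivative costs at most $\ell^{-2}$. The slices are uniformly spacelike for $\tilde g$. Hence the standard energy inequality holds with a constant independent of $\ell$.

We claim that
\begin{equation}\label{eq:energy}
\sup_t\sum_{l\le j+1}\|\nabla^lz(t)\|_{L^2(\Sigma)}=O(\ell^{7-2j}),\qquad j=0,1,2,3 .
\end{equation}
On $\Sigma_{t_*}$ this follows by using the equation to compute time derivatives. For other times, commute the equation with $j$ derivatives and argue by induction on $j$. The commutator terms containing $j+1$ derivatives of $z$ have bounded coefficients and are handled by Gronwall's lemma. The remaining terms, and the source, are $O(\ell^{7-2j})$ in $L^2(\Sigma)$ by the inductive hypothesis. This proves \eqref{eq:energy}.

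By the embedding $H^2(\Sigma)\subset C^0(\Sigma)$, we conclude that $\|z\|_{C^2(M)}=O(\ell)$. Thus $\Omega=\Omega_7+z$ satisfies
\[
P(\tilde g,\Omega)=0,\qquad\|\Omega-1\|_{C^2(M)}=O(\ell).
\]

\subsection{Conclusion}
Put $g_\ell=\Omega^2\tilde g$. Its scalar curvature vanishes. The Christoffel symbols of $\tilde g$ are bounded, so the conformal factor changes the Ricci tensor by $O(\ell)$. Uniformly on $M$ we therefore have
\begin{equation}\label{eq:final}
g_\ell=g+O(\ell),\qquad\nabla g_\ell=\nabla g+\phi'\,\xi\otimes\p+O(\ell),\qquad\Ric(g_\ell)=T+O(\ell).
\end{equation}
By \eqref{eq:T}, $g_\ell$ is a radiation metric for small $\ell$.

Suppose that $K$ lies in $\{t>\tau\}$ or in $\{t<\tau\}$. Outside that set $\tilde g=g$, and the sources of all wave equations above vanish there, by induction. With our choice of $t_*$ this gives $g_\ell=g$ outside that set.

It remains to check \eqref{eq:mainest}. The difference $g_\ell-g$ tends to zero uniformly and has bounded gradient. Since $\omega(r)/r\to\infty$, it tends to zero in $C^\omega$. By Lemmas~\ref{lem:average} and~\ref{lem:wave},
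\[
\limsup_{\ell\to0}d(g_\ell,g)\le C\sigma^{7/4}.
\]
We fix $\sigma$ so that Lemma~\ref{lem:Ricci} holds and the right-hand side is less than $\delta$.

The mean of $\phi'$ is zero, and the mean of $(\phi')^2$ is $2a^2$ by \eqref{eq:norm}. Using \eqref{eq:pol}, \eqref{eq:T}, \eqref{eq:final} and Lemma~\ref{lem:average}, we obtain, uniformly in $t$,
\begin{align*}
E(g_\ell)&\to E(g)+\int_{\Sigma_t}2a^2|\xi|^2|\p|^2=E(g)+qG,\\
D(g_\ell)&\to\int_{\Sigma_t}\tr_mS=D(g)-G .
\end{align*}
Hence $g_1=g_\ell$ satisfies \eqref{eq:mainest} for small $\ell$. This proves Proposition~\ref{prop:main}. \qed

\end{document}
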